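\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\brw}{\mathcal R}
\newcommand{\mbrw}{\mathcal S}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\BM}{\mathsf B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Tightness for the GFF in arbitrary domains]
{Tightness of the maximum of the two-dimensional discrete Gaussian free field in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the discrete Gaussian free field (GFF) on an arbitrary finite subset of $\Z^2$, with Dirichlet boundary conditions and an arbitrary nonnegative mass. We prove that the variance of its maximum is bounded by an absolute constant. Thus the tightness theorem of Bramson and Zeitouni holds with no assumption on the domain. More precisely, we determine the entire right tail and the variance of the maximum up to absolute multiplicative constants, and its mean up to an error of the order of the standard deviation. The answers depend only on the diagonal of the Green function. For a box, we also find the exact double exponential rate of the left tail.
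\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\Z^2$ be finite and nonempty, and let $\kappa:D\to[0,\infty)$. Let $\{w_t\}_{t\ge0}$ be a continuous time simple random walk with jump rate $1$. We kill it when it leaves $D$, and also at rate $\kappa(w_t)$, and call the killing time $\zeta$. The GFF in $D$ is the centered Gaussian field $\{\X_x^D\}_{x\in D}$ with covariance
$$G_D(x,y)=E^x\int_0^\zeta\one_{w_t=y}\,dt .$$
The usual massless field is the case $\kappa=0$. We write $\X_D^*=\max_{x\in D}\X^D_x$ and
$$g=2/\pi,\qquad \alpha=\sqrt{2\pi},\qquad \mu(s)=\alpha s-\frac{3}{2\alpha}\log(1+s).$$

For the box $V_N=\{1,\dots,N\}^2$ with $\kappa=0$, Bramson and Zeitouni \cite{BZ} proved that $\X^*_{V_N}-E\X^*_{V_N}$ is tight and that $E\X^*_{V_N}=m_N+O(1)$, where $m_N=\mu(g\log N)$. Our first result removes all assumptions on the domain.

\begin{theorem}\label{thm-tight}
There are absolute constants $c,C>0$ such that, for all $D$, $\kappa$ and $t\ge0$,
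$$P(\X_D^*\ge E\X_D^*+t)\le C(1+t)e^{-\sqrt{2\pi}\,t},\qquad
P(\X_D^*\le E\X_D^*-t)\le Ce^{-ct^2}.$$
In particular, $\sup_{D,\kappa}\Var\X_D^*<\infty$.
\end{theorem}

Up to the constants, neither bound can be improved. The first is attained by large boxes \cite{DZ}, and the second by a single point.

The work \cite{BZ} followed the law of large numbers of \cite{BDG} and the subsequential tightness of \cite{BDZ}, and it has been refined considerably since. For the box, Ding \cite{Di} showed that the right tail is exponential and the left tail double exponential. Ding and Zeitouni \cite{DZ} showed that $P(\X^*_{V_N}\ge m_N+\lambda)$ is of order $\lambda e^{-\alpha\lambda}$ for $1\le\lambda<\sqrt{\log N}$. Bramson, Ding and Zeitouni \cite{BDiZ} proved convergence in law. Biskup and Louidor \cite{BL} extended the convergence to dilations of a fixed bounded open set with finitely many boundary components, each of positive diameter. General logarithmically correlated fields are treated in \cite{Ma,DRZ} and, allowing sparse defects, in \cite{SZ}.

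In all these results there is one macroscopic scale $N$, the centering is $m_N+O(1)$ up to normalization, and the constants depend on the shape of the domain or on assumed covariance bounds. A general $D$ may have holes and narrow passages at all scales, and parts of very different sizes may compete for the maximum. To our knowledge, no bound uniform in $D$ was known. On many other recurrent graphs tightness fails \cite{KZ}.

We deduce Theorem \ref{thm-tight} from a two-sided estimate. Let $\Phi$ be the standard normal distribution function and $\bar\Phi=1-\Phi$. Set $s_x=G_D(x,x)$, $s_*=\max_{x\in D}s_x$, and
$$\chi(s,m)=\min\Big\{1,\frac{1+(m-\mu(s))_+}{s}\Big\},\qquad
\psi(s,m)=\bar\Phi\Big(\frac m{\sqrt s}\Big)\chi(s,m),$$
$$Z(m)=\sum_{x\in D}\psi(s_x,m).$$
Thus $Z(m)$ is the expected number of points above level $m$, with each point discounted by a ballot factor. We write $a\asymp b$ if $a/b$ lies between two absolute positive constants. The following is our main result.

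\begin{theorem}\label{thm-main}
For all $D$, $\kappa$ and $m\ge\mu(s_*)$,
\begin{equation}\label{eq-main}
P(\X_D^*\ge m)\asymp\min\{1,Z(m)\}.
\end{equation}
Moreover, $Z(\mu(s_*))\ge c$, so that $P(\X_D^*\ge m)\asymp1$ for $m\le\mu(s_*)$.
\end{theorem}

The mean and the variance can be read off from \eqref{eq-main}. Define
$$m_D=\min\{m\ge\mu(s_*):Z(m)\le1\},\qquad
\sigma_D^2=\sum_{x\in D}\psi(s_x,m_D)\Big(\frac{s_x}{m_D+\sqrt{s_x}}\Big)^2,$$
and note that $\sigma_D\le s_*/m_D\le1$.

\begin{theorem}\label{thm-mean}
For all $D$ and $\kappa$,
$$|E\X_D^*-m_D|\le C\sigma_D,\qquad \Var\X_D^*\asymp\sigma_D^2 .$$
\end{theorem}

For example, if $\kappa=0$ and $D$ is an $N\times L$ rectangle with $3\le N\le L\le N^K$, then
\begin{equation}\label{eq-rect}
\begin{split}
E\X_D^*={}&2\sqrt{\frac{\log N\log(NL)}{\pi}}\\
&-\sqrt{\frac{\log N}{\pi\log(NL)}}\Big(\frac32\log\log N-\log\log\frac{eL}{N}\Big)+O_K(1).
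\end{split}
\end{equation}
The case $L=N$ is the formula of \cite{BZ}. As $L$ grows, the factor $3/2$ of branching random walks crosses over to the factor $1/2$ of independent variables.

For the box, Theorem \ref{thm-main} extends the right tail estimate of \cite{DZ} to all $\lambda\ge0$. The exponent of the left tail is posed as an open problem in \cite{DZ}. We determine it as well.

\begin{theorem}\label{thm-left}
Let $\kappa=0$. For $N\ge 2$ and $0\le t\le g\log N$,
$$-\log P(\X^*_{V_N}\le\mu(t))\asymp Ne^{-t/g}.$$
In particular, for $0\le\lambda\le m_N/2$,
$$\exp\big(-Ce^{\lambda\sqrt{\pi/8}}\big)\le P(\X^*_{V_N}\le m_N-\lambda)\le\exp\big(-ce^{\lambda\sqrt{\pi/8}}\big).$$
\end{theorem}

For general $D$ we do not obtain a matching lower bound on the left tail, and we do not identify limit laws.

The proof of Theorem \ref{thm-main} has three components. The first is a fact from potential theory, Lemma \ref{lem-fat}. Attach to $x$ the radius $R_x=e^{s_x/g}$, a lattice analog of the conformal radius that appears in \cite{BL}. However irregular $D$ is, a positive fraction of the disc of radius $R_x$ around $x$ has variance at least $s_x-C$, even after the field is set to zero outside that disc. A covering argument then splits $D$ into cells that behave like independent boxes of different sizes.

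The second component is the comparison of each cell with a branching random walk (BRW) and with the modified branching random walk (MBRW). The MBRW and this strategy come from \cite{BZ}, and we apply Slepian's inequality in the manner of \cite{DZ,DRZ}.

These comparisons change variances by $O(1)$, which is too much at points where $m/s_x$ is large. The third component is a direct second moment estimate for such points.

Section \ref{sec-prelim} contains the Gaussian tools, the two branching models and the covariance estimates. Sections \ref{sec-ub} and \ref{sec-lb} prove the two halves of Theorem \ref{thm-main}. Theorems \ref{thm-tight} and \ref{thm-mean} are deduced in Section \ref{sec-mean}, and Theorem \ref{thm-left} is proved in Section \ref{sec-left}. The tail bounds for the branching models are proved in Section \ref{sec-brw}, using Brownian estimates collected in the appendix.

\medskip
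\noindent{\bf Notation:} $c$ and $C$ are positive constants that may differ between occurrences. They never depend on $D$ or $\kappa$, and a subscript $K$ allows dependence on $K$. The norm $|\cdot|$ is Euclidean, $B(x,r)=\{y\in\Z^2:|y-x|<r\}$, and $\log_+r=\log(r\vee1)$. We abbreviate $\X^D$ to $\X$. For $U\subset D$, the objects $G_U$ and $\X^U$ are defined with the restriction of $\kappa$, while $G^0_U$ is the Green function of any finite $U\subset\Z^2$ without mass. Green functions are extended by zero.

\section{Preliminaries and approximations}\label{sec-prelim}

\subsection{Gaussian inequalities}
We use three classical results, due to Slepian \cite{Sl}, Ehrhard \cite{Eh} and Pitt \cite{Pi}, respectively.

\begin{lemma}\label{lem-gauss}
Let $Y$ and $Y'$ be centered Gaussian fields on a finite set.
\begin{enumerate}
\item[(a)] If they have equal variances and $\Cov(Y_x,Y_y)\le\Cov(Y'_x,Y'_y)$ for all $x,y$, then $P(\max Y\ge m)\ge P(\max Y'\ge m)$ for all $m$.
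\item[(b)] The function $m\mapsto\Phi^{-1}(P(\max Y\le m))$ is concave.
\item[(c)] If all covariances of $Y$ are nonnegative, then decreasing events for $Y$ are positively correlated.
\end{enumerate}
\end{lemma}

If $Y$ and $Y'$ are independent, then evaluating $Y'$ at the maximizer of $Y$ gives
\begin{equation}\label{eq-half}
P(\max(Y+Y')\ge m)\ge\tfrac12P(\max Y\ge m).
\end{equation}
For $U\subset D$, the Markov property gives $\X^D=\X^U+\phi$, where $\phi$ is a centered Gaussian field independent of $\X^U$. The restrictions of $\X^U$ to distinct connected components of $U$ are independent. Finally,
\begin{equation}\label{eq-Phi}
\bar\Phi(z)\asymp\frac{e^{-z^2/2}}{1+z},\qquad
\bar\Phi(z')\le\bar\Phi(z)e^{-(z'^2-z^2)/2}\qquad(0\le z\le z').
\end{equation}

\subsection{The function $\psi$}
Put
$$\gamma=\gamma(s)=\frac{\mu(s)}s,\qquad H(s,m)=e^{\pi s}\psi(s,m),\qquad \ell(s,m)=\frac{s}{m+\sqrt s}.$$
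Note that $\alpha^2/2=2/g=\pi$, so that $R_x^2=e^{\pi s_x}$. We have $1.9\le\mu'\le\alpha$, hence $1.9\le\gamma\le\alpha$. Also,
\begin{equation}\label{eq-theta}
\Big(\pi-\frac{\gamma^2}2\Big)s=\frac32\log(1+s)-\frac{(\alpha-\gamma)^2s}2,\qquad(\alpha-\gamma)^2s\le C.
\end{equation}

\begin{lemma}\label{lem-psi}
\begin{enumerate}
\item[(a)] If $m\ge\mu(s)$, $t\ge0$ and $\ell=\ell(s,m)$, then
$$\frac{\psi(s,m+t)}{\psi(s,m)}\le\min\big\{1,\ C(1+t)e^{-\alpha t},\ 2e^{-t/(3\ell)}\big\},\qquad\frac{\psi(s,m+\ell)}{\psi(s,m)}\ge c.$$
\item[(b)] If $0<s'\le s$ and $m\ge\mu(s)$, then $\psi(s',m)\le Ce^{-(s-s')}\psi(s,m)$.
\item[(c)] If $s,s'\ge1$, $m,m'\in[0,Ks]$ and $|s-s'|,|m-m'|\le K$, then $\psi(s,m)\asymp_K\psi(s',m')$.
\item[(d)] $H(s,\mu(s))\asymp1$ for all $s>0$. If $s\ge1$ and $0\le\lambda\le Ks$, then
$$H(s,\mu(s)+\lambda)\asymp_K(1+\lambda)e^{-\gamma\lambda-\lambda^2/2s}.$$
\end{enumerate}
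\end{lemma}

\begin{proof}
(a) By \eqref{eq-Phi}, the first ratio is at most $(1+t)e^{-mt/s-t^2/2s}$. The three upper bounds follow from $m/s\ge\gamma\ge1.9$, from $(\alpha-\gamma)t-t^2/2s\le(\alpha-\gamma)^2s/2$, and from $t^2/2s\ge t/\sqrt s-1/2$. For the lower bound, $\chi$ is nondecreasing in $m$ and $\bar\Phi(z+1/(1+z))\ge c\bar\Phi(z)$.

(b) Let $\delta=s-s'$. By \eqref{eq-Phi}, the ratio of the Gaussian factors is at most $e^{-m^2\delta/2s^2}\le e^{-1.8\delta}$. Further,
$$\chi(s',m)\le\frac{2(1+m-\mu(s)+\alpha\delta)}{1+s'},\qquad\frac{1+s}{1+s'}\le1+\delta,$$
so $\chi(s',m)\le C(1+\delta)^2\chi(s,m)$.

Part (c) follows from \eqref{eq-Phi}, since $m^2/s-m'^2/s'=O_K(1)$ and $\mu$ is Lipschitz. In the range of (d), $\psi(s,\mu(s)+\lambda)\asymp_K(1+\lambda)s^{-3/2}e^{-(\gamma s+\lambda)^2/2s}$, and \eqref{eq-theta} applies. The first claim of (d) is clear for $s\le1$.
\end{proof}

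\subsection{Branching random walks and modified branching random walks}
Let $v=g\log2$ and $s=nv$ with $n$ an integer. The dyadic subsquares of $\{0,\dots,2^n-1\}^2$ form a $4$-ary tree of depth $n$. Attach to each edge an independent Brownian motion of duration $v$, and let $\brw_x(t)$, $0\le t\le s$, be their concatenation along the path from the root to $x$. This is the BRW. The variables $\brw_x=\brw_x(s)$ have variance $s$, and
\begin{equation}\label{eq-covR}
\Cov(\brw_x,\brw_y)\le s-g\log_+|x-y|+1 .
\end{equation}

We use a continuous time form of the MBRW. Let $J(z)=(1-|z_1|)_+(1-|z_2|)_+$, the area of overlap of two unit squares shifted by $z$. For $s>0$, let $\mbrw_x(t)$, $x\in\Z^2$, $0\le t\le s$, be the centered Gaussian field with
$$\Cov(\mbrw_x(t),\mbrw_y(t'))=\int_0^{t\wedge t'}J\big(e^{(r-s)/g}(x-y)\big)\,dr .$$
The field has independent increments in $t$, and each $\mbrw_x(\cdot)$ is a standard Brownian motion. For $x\ne y$, the increments of $\mbrw_x$ and $\mbrw_y$ after time $s-g\log|x-y|_\infty$ are independent. Since $J(z)\ge(1-2|z|_\infty)_+$, the variables $\mbrw_x=\mbrw_x(s)$ satisfy
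\begin{equation}\label{eq-covS}
\Cov(\mbrw_x,\mbrw_y)\ge s-g\log_+|x-y|-2 .
\end{equation}

The next proposition is proved in Section \ref{sec-brw}.

\begin{proposition}\label{prop-brw}
Let $s\ge1$ and $0\le m\le Ks$.
\begin{enumerate}
\item[(a)] If $s=nv$, then $P(\max_x\brw_x\ge m)\le C_KH(s,m)$.
\item[(b)] If $m\ge\mu(s)$ and $A\subset\Z^2$ has diameter at most $e^{s/g}$, then
$P(\max_{A}\mbrw_x\ge m)\ge c_K|A|\psi(s,m)$.
\end{enumerate}
\end{proposition}

\subsection{Covariance estimates}
We recall some standard facts; see \cite[Sections 4.4 and 6.3]{LL}. The potential kernel satisfies $a(z)=g\log|z|+c_0+O(|z|^{-2})$. For $r\ge1$ and $y\in B(x,r)$,
\begin{equation}\label{eq-disc}
G^0_{B(x,r)}(x,y)=g\log r-g\log_+|x-y|+O(1).
\end{equation}
The exit distribution of $B(x,r)$, seen from $x$, gives mass at most $C/r$ to each point. Averaging over radii shows that a nonnegative function $u$ that is subharmonic on $B(x,r)$ satisfies
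\begin{equation}\label{eq-mv}
u(x)\le Cr^{-2}\sum_{y\in B(x,r)}u(y).
\end{equation}
For $f$ vanishing off $D$, let
$$\EE(f)=\frac14\sum_{\{x,y\}:\,|x-y|=1}(f(x)-f(y))^2+\sum_{x\in D}\kappa(x)f(x)^2 .$$
The density of $\X$ is proportional to $e^{-\EE/2}$. Hence
\begin{equation}\label{eq-var}
E(\X_x-\X_y)^2=\sup_f\frac{(f(x)-f(y))^2}{\EE(f)} .
\end{equation}

\begin{lemma}\label{lem-cov}
For distinct $x,y\in D$,
\begin{gather}
c\min\{s_x,\log(1+|x-y|)\}\le E(\X_x-\X_y)^2\le2g\log|x-y|+C,\label{eq-incr}\\
G_D(x,y)\le Cs_xs_y\exp\big(-ce^{-\pi s_*}|x-y|\big).\label{eq-decay}
\end{gather}
\end{lemma}

\begin{proof}
Dropping $\kappa$ and allowing all finitely supported $f$ increases \eqref{eq-var} to the effective resistance $2a(x-y)$. This gives the upper bound in \eqref{eq-incr}. For the lower bound, let $B=B(x,|x-y|)$ and
$$f=\min\big\{G_D(x,\cdot)/s_x,\ G^0_B(x,\cdot)/G^0_B(x,x)\big\}.$$
Then $f(x)=1$, $f(y)=0$ and $\EE(f)\le1/s_x+1/G^0_B(x,x)$. It remains to note that $G_B^0(x,x)\ge c\log(1+|x-y|)$.

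For \eqref{eq-decay}, take $r=Ce^{\pi s_*}$ with $C$ so large that $G^0_{B(z,r)}(z,z)\ge2s_*$. Let $z\in D$, and let $T$ be the exit time from $B(z,r)$ of the unkilled walk. Splitting the time spent at $z$ at the instant $\zeta$ gives
$$G^0_{B(z,r)}(z,z)\le s_z+P^z(\zeta<T)\,G^0_{B(z,r)}(z,z),$$
so $P^z(\zeta<T)\ge1/2$. By iteration, the walk from $z$ reaches $y$ before time $\zeta$ with probability at most $2^{-\lfloor|z-y|/(r+1)\rfloor}$. The walk from $x$ survives its first holding time with probability $1/(1+\kappa(x))\le s_x$. Since $G_D(x,y)=s_yP^x(\text{hit $y$ before }\zeta)$, the claim follows.
\end{proof}

The next lemma takes the place of regularity of the boundary.

\begin{lemma}\label{lem-fat}
There are absolute constants $c_1,C_1>0$ with the following property. If $s_x\ge C_1+1$, then there is a set $F\subset D\cap B(x,R_x)$ with $|F|\ge c_1R_x^2$ and
$$G_{D\cap B(x,R_x)}(y,y)\ge s_x-C_1\qquad\text{for all }y\in F.$$
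\end{lemma}

\begin{proof}
Let $r=\eps R_x$, where $\eps\le1/3$ is an absolute constant chosen below. By increasing $C_1$, we may assume that $r$ is large. Put $u=G_D(x,\cdot)$ and $B=B(x,r)$.

We first find many points at which $u\ge c$. The function $u$ is subharmonic on $\Z^2\setminus\{x\}$, and $u-G_B^0(x,\cdot)$ is subharmonic on $B$. Let $b=\max_{B^c}u$. By the maximum principle, $b=u(y_0)$ for some $y_0$ with $r\le|y_0-x|<r+1$, and
$$u\le b+G^0_B(x,\cdot).$$
At $x$, this and \eqref{eq-disc} give $b\ge g\log(1/\eps)-C$. We fix $\eps$ so that $b\ge1$. On $B(y_0,r/2)$ we then have $u\le b+C\le Cb$, while by \eqref{eq-mv} the average of $u$ over this disc is at least $cb$. Therefore $u\ge c$ on a set $F_0\subset D\cap B(x,2r)$ with $|F_0|\ge cr^2$.

Next we show that killing is weak at most of these points. By the Markov property, for every $t>0$,
\begin{equation}\label{eq-kill}
\sum_{y\in D}G_D(x,y)P^y(\zeta\le t)=\int_0^\infty P^x(t'<\zeta\le t'+t)\,dt'=E^x(\zeta\wedge t)\le t .
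\end{equation}
Set $\delta(y)=\int_0^{r^2}P^y(\zeta\le t)\,dt/t$. By \eqref{eq-kill}, $\sum_yu(y)\delta(y)\le r^2$. Hence $\delta\le C$ on a subset $F$ that contains at least half of $F_0$.

Finally, fix $y\in F$. Let $p_t$ and $p_t^D$ be the transition kernels of the unkilled and the killed walk. Both are symmetric, and $p_t^D\le p_t\le C/t$. Thus
$$p_t(y,y)-p^D_t(y,y)=\sum_z\big(p_{t/2}(y,z)^2-p^D_{t/2}(y,z)^2\big)\le\frac Ct\,P^y(\zeta\le t).$$
Let $T$ be the exit time from $B'=B(y,r)$. Then $P^y(w_t=y,\,t<T)\le Ct^{-1}P^y(T>t/2)$ and $E^yT\le(r+1)^2$. Using the previous display for $t\le r^2$ and this bound for $t>r^2$, we obtain
\begin{align*}
G^0_{B'}(y,y)-G_{D\cap B'}(y,y)&=\int_0^\infty P^y(w_t=y,\ \zeta\le t<T)\,dt\\
&\le C\delta(y)+Cr^{-2}E^yT\le C.
\end{align*}
Since $B'\subset B(x,R_x)$ and $G^0_{B'}(y,y)\ge s_x-C$, the lemma follows.
\end{proof}

\section{The upper bound}\label{sec-ub}

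We start with a single cell.

\begin{lemma}\label{lem-cell}
Let $s>0$ and $m\ge\mu(s)$. Suppose that $A\subset D$ has diameter at most $Ke^{s/g}$ and that $s_x\le s$ on $A$. Then
$$P(\max_A\X_x\ge m)\le C_KH(s,m).$$
\end{lemma}

\begin{proof}
Assume first that $A$ lies in a square of side $e^{s/g}$ and that $s-1<s_x\le s$ on $A$. If $s\le2$ or $m\ge(\alpha+1)s$, then $\chi(s,m)\ge1/2$ and a union bound suffices.

Otherwise, let $Y_x=\sqrt{s/s_x}\,\X_x$. By \eqref{eq-incr},
$$\Cov(Y_x,Y_y)\ge G_D(x,y)\ge s-g\log_+|x-y|-C.$$
Translate $A$ into $\{0,\dots,2^n-1\}^2$, where $n=\lceil s/v\rceil+1$. Consider the BRW of depth $n+k$, with variance $s'=(n+k)v$, and let $\xi$ be an independent standard Gaussian variable. If $k$ is a large absolute constant, then by \eqref{eq-covR} the field $Y_x+\sqrt{s'-s}\,\xi$ has the same variances as $\brw_{2^kx}$ and larger covariances. By \eqref{eq-half}, Lemma \ref{lem-gauss}(a), Proposition \ref{prop-brw}(a) and Lemma \ref{lem-psi}(c),
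$$P(\max_A\X_x\ge m)\le P(\max_AY_x\ge m)\le2P(\max\brw_x\ge m)\le CH(s,m).$$

In general, for each integer $0\le j<s$, cover $\{x\in A:s-j-1<s_x\le s-j\}$ by $C_Ke^{\pi j}$ squares of side $e^{(s-j)/g}$. By the first case and Lemma \ref{lem-psi}(b), the probability in question is at most
$$C_K\sum_je^{\pi j}H(s-j,m)\le C_K\sum_je^{-j}H(s,m).\qedhere$$
\end{proof}

We now decompose $D$. Let $\beta\ge\alpha+1$ and $s_0\ge C_1+1$ be absolute constants, to be fixed in Section \ref{sec-lb}. Given $m\ge\mu(s_*)$, set
$$D'=\{x\in D:s_x\ge s_0\vee(m/\beta)\},\qquad D''=D\setminus D',\qquad p_x=P(\X_x\ge m).$$
On $D''$ we have $\chi(s_x,m)\ge1/s_0$, so that
\begin{equation}\label{eq-D2}
\psi(s_x,m)\asymp p_x\qquad(x\in D'').
\end{equation}

Choose points $x_1,x_2,\dots$ successively, with $x_i$ a point of largest variance in
$$D'_i=D'\setminus\bigcup_{j<i}B(x_j,3R_{x_j}),$$
and stop when this set is empty. Put
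$$A_i=D_i'\cap B(x_i,3R_{x_i}),\qquad Q_i=D\cap B(x_i,R_{x_i}),\qquad \Sigma=\sum_iH(s_{x_i},m).$$
The cells $A_i$ partition $D'$, and $s_x\le s_{x_i}$ on $A_i$. The radii $R_{x_i}$ are nonincreasing, so the sets $Q_i$ are at mutual distance greater than $1$. Let $F_i\subset Q_i$ be the set that Lemma \ref{lem-fat} provides for $x_i$.

\begin{lemma}\label{lem-sigma}
We have $c\sum_{x\in D'}\psi(s_x,m)\le\Sigma\le CZ(m)$.
\end{lemma}

\begin{proof}
The first inequality follows from $|A_i|\le Ce^{\pi s_{x_i}}$ and Lemma \ref{lem-psi}(b). For $y\in F_i$ we have $s_y\ge s_{x_i}-C_1\ge1$. Since $\mu(s_y)\le m\le\beta s_{x_i}$, Lemma \ref{lem-psi}(b) and (c) give
$$\psi(s_y,m)\ge c\psi(s_{x_i}-C_1,m)\ge c\psi(s_{x_i},m).$$
The $F_i$ are disjoint and $|F_i|\ge c_1e^{\pi s_{x_i}}$, which proves the second inequality.
\end{proof}

Apply Lemma \ref{lem-cell} to each $A_i$ and a union bound to $D''$. With \eqref{eq-D2} and Lemma \ref{lem-sigma}, this yields
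$$P(\X_D^*\ge m)\le C\Sigma+\sum_{x\in D''}p_x\le CZ(m),$$
which is the upper bound in \eqref{eq-main}.

We also obtain $Z(\mu(s_*))\ge c$. If $s_*\ge s_0$ and $m=\mu(s_*)$, then $D'$ contains a point of variance $s_*$, so $\Sigma\ge H(s_*,\mu(s_*))\ge c$. If $s_*<s_0$, the single term $\psi(s_*,\mu(s_*))$ is at least $c$.

\section{The lower bound}\label{sec-lb}

We treat $D''$ and $D'$ in turn.

\begin{lemma}\label{lem-low}
There is an absolute constant $\beta\ge\alpha+1$ such that, for every choice of $s_0$ and every $m\ge\mu(s_*)$,
$$P(\max_{D''}\X_x\ge m)\ge c_{s_0}\min\Big\{1,\sum_{x\in D''}p_x\Big\}.$$
\end{lemma}

\begin{proof}
Let $h=\sum_{x\in D''}\one_{\X_x\ge m}$ and $p_{xy}=P(\X_x\ge m,\X_y\ge m)$. By the Cauchy--Schwarz inequality, it suffices to show that $Eh^2\le C_{s_0}Eh+C(Eh)^2$. Since $s_*\le m$, \eqref{eq-decay} gives an absolute constant $C_2$ such that
$$G_D(x,y)\le\frac{s_xs_y}{2(1+m)^2}\qquad\text{whenever }|x-y|>L:=C_2e^{4m}.$$

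Consider first $|x-y|>L$. Let $\rho\ge0$ be the correlation of $\X_x$ and $\X_y$, and put $z_x=m/\sqrt{s_x}$. The last display and $s_*\le m$ show that $\rho\le1/2$ and that $\rho z_x$, $\rho z_y$ and $\rho z_xz_y$ are at most $1$. With $\varphi=\Phi'$, the joint density of the normalized pair at $(z_x+u,z_y+u')$, where $u,u'\ge0$, is therefore at most
\begin{multline*}
C\varphi(z_x+u)\varphi(z_y+u')e^{\rho(z_x+u)(z_y+u')}\\
\le C\varphi(z_x+u)e^{u+u^2/4}\,\varphi(z_y+u')e^{u'+u'^2/4}.
\end{multline*}
For $z\ge0$ we have $\int_0^\infty\varphi(z+u)e^{u+u^2/4}du\le C\varphi(z)/(1+z)\le C\bar\Phi(z)$. Thus $p_{xy}\le Cp_xp_y$, and these pairs contribute at most $C(Eh)^2$.

For the other pairs it suffices, by symmetry, to show that for each $y\in D''$,
\begin{equation}\label{eq-near}
\sum_{x:\ 0<|x-y|\le L,\ s_x\le s_y}p_{xy}\le C_{s_0}p_y .
\end{equation}
If $m\le\beta s_0$, then $L\le C_{s_0}$ and \eqref{eq-near} is trivial. Otherwise $s_y\le m/\beta$. Put $d^2=E(\X_x-\X_y)^2$, so that $\Var(\X_x+\X_y)\le4s_y-d^2$. By \eqref{eq-Phi} and \eqref{eq-incr},
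\begin{align*}
p_{xy}\le P(\X_x+\X_y\ge2m)&\le p_y\exp\Big(-\frac{m^2d^2}{8s_y^2}\Big)\\
&\le p_y\exp\big(-c\min\{\beta m,\ \beta^2\log(1+|x-y|)\}\big),
\end{align*}
with $c$ absolute. For $\beta$ large, this is at most $p_y\big(e^{-8m}+(1+|x-y|)^{-3}\big)$. Summing over the at most $Ce^{8m}$ points $x$ proves \eqref{eq-near}.
\end{proof}

\begin{lemma}\label{lem-log}
For each $K\ge1$ there is $s(K)$ such that the following holds. Let $s\ge s(K)$ and $\mu(s)\le m\le Ks$. Let $Y$ be a centered Gaussian field on a set $A\subset\Z^2$ of diameter at most $Ke^{s/g}$, with
$$\Var Y_x\ge s-K,\qquad0\le\Cov(Y_x,Y_y)\le s-g\log_+|x-y|+K\qquad(x,y\in A).$$
Then $P(\max_AY_x\ge m)\ge c_K|A|\psi(s,m)$.
\end{lemma}

\begin{proof}
Let $Y'_x=\sqrt{s/\Var Y_x}\,Y_x$. The normalizing factors are $1+O_K(1/s)$. Hence there is $m'\in[m,m+C_K]$ such that $Y'_x\ge m'$ implies $Y_x\ge m$, and
$$\Cov(Y'_x,Y'_y)\le s-g\log_+|x-y|+C_K.$$
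Fix an integer $k$ with $kv\ge C_K+2$. Choose $A'\subset A$ of diameter at most $e^{s/g}$, lying in one coset of $2^k\Z^2$, with $|A'|\ge c_K|A|$. After a translation, $A'\subset2^k\Z^2$.

Take the MBRW with variance $s'=s-kv$, and an independent standard Gaussian variable $\xi$. By \eqref{eq-covS}, the field $\mbrw_{2^{-k}x}+\sqrt{kv}\,\xi$ on $A'$ has variance $s$ and larger covariances than $Y'$. Lemma \ref{lem-gauss}(a), \eqref{eq-half} and Proposition \ref{prop-brw}(b) give
$$P(\max_{A'}Y'_x\ge m')\ge\tfrac12P(\max_{2^{-k}A'}\mbrw_x\ge m')\ge c_K|A'|\psi(s',m').$$
Lemma \ref{lem-psi}(c) finishes the proof.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm-main}]
Fix $\beta$ as in Lemma \ref{lem-low}. For $y,z\in F_i$, Lemma \ref{lem-fat} and \eqref{eq-disc} give
$$G_{Q_i}(y,y)\ge s_{x_i}-C_1,\qquad G_{Q_i}(y,z)\le G^0_{B(y,2R_{x_i})}(y,z)\le s_{x_i}-g\log_+|y-z|+C.$$
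Also $\mu(s_{x_i})\le m\le\beta s_{x_i}$. So the field $\X^{Q_i}$ on $F_i$ satisfies the hypotheses of Lemma \ref{lem-log}, with $s=s_{x_i}$ and an absolute constant $K$, once we fix $s_0=s(K)\vee(C_1+1)$. Therefore
$$q_i:=P(\X^*_{Q_i}\ge m)\ge cH(s_{x_i},m).$$
Let $U=\bigcup_iQ_i$. The restrictions of $\X^U$ to the sets $Q_i$ are independent, with the laws of the $\X^{Q_i}$. By the Markov property and \eqref{eq-half},
$$P(\X_D^*\ge m)\ge\frac12\Big(1-\prod_i(1-q_i)\Big)\ge c\min\{1,\Sigma\}.$$
By Lemma \ref{lem-sigma}, $Z(m)\le C\Sigma+\sum_{D''}p_x$. The lower bound in \eqref{eq-main} now follows from the last display and Lemma \ref{lem-low}.
\end{proof}

\section{Proofs of Theorems \ref{thm-tight} and \ref{thm-mean}}\label{sec-mean}

Write $M=\X_D^*$, $\ell_x(m)=\ell(s_x,m)$ and $V(m)=\sum_x\psi(s_x,m)\ell_x(m)^2$, so that $\sigma_D^2=V(m_D)$. On $[\mu(s_*),\infty)$ the function $Z$ is continuous and decreases to $0$. Hence $c\le Z(m_D)\le1$. Theorem \ref{thm-main} and Lemma \ref{lem-psi}(a) give
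\begin{equation}\label{eq-right}
P(M\ge m_D)\ge c_2,\qquad P(M\ge m_D+t)\le C(1+t)e^{-\alpha t}\quad(t\ge0),
\end{equation}
with $c_2\in(0,1)$ absolute. For $m\ge m_D$, they also give
\begin{equation}\label{eq-V}
E(M-m)_+^2\asymp\int_0^\infty tZ(m+t)\,dt\asymp V(m).
\end{equation}

We control the left tail by concavity, an idea of Paouris and Valettas \cite{PV}. By \eqref{eq-V}, there is $C_3$ with $P(M>m_D+C_3\sigma_D)\le c_2/2$. The concave function $\Phi^{-1}(P(M\le m))$ is thus at most $\Phi^{-1}(1-c_2)$ at $m_D$, and at least $\Phi^{-1}(1-c_2/2)$ at $m_D+C_3\sigma_D$. So it is at most $C-ct$ at $m_D-t\sigma_D$, and
\begin{equation}\label{eq-lefttail}
P(M\le m_D-t\sigma_D)\le Ce^{-ct^2}\qquad(t\ge0).
\end{equation}
By \eqref{eq-V} and \eqref{eq-lefttail}, $E(M-m_D)^2\le C\sigma_D^2$. Hence $|EM-m_D|\le C\sigma_D$ and $\Var M\le C\sigma_D^2$. As $\sigma_D\le1$, Theorem \ref{thm-tight} follows from \eqref{eq-right} and \eqref{eq-lefttail}.

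It remains to bound the variance from below. Choose $m'=m_D+\delta$ with $Z(m')=\eps$. Here $\eps$ is an absolute constant, small enough that $\delta>0$ and $P(M\ge m')\le1/2$. With $\tilde M$ an independent copy of $M$,
$$\Var M=E(M-\tilde M)_+^2\ge\tfrac12E(M-m')_+^2\ge cV(m').$$
Fix $\eta>0$ with $2e^{-1/(3\eta)}\le\eps/2$. By Lemma \ref{lem-psi}(a), the points with $\ell_x(m_D)\le\eta\delta$ contribute at most $\eps/2$ to $Z(m')$. At every other point, $\sqrt{s_x}\ge\ell_x(m_D)>\eta\delta$, and so
$$\ell_x(m')\ge\frac{\ell_x(m_D)}{1+1/\eta}\ge c\delta.$$
Thus $V(m')\ge c\delta^2$. Using \eqref{eq-V} twice,
$$\sigma_D^2\le CE(M-m_D)_+^2\le C\delta^2+CE(M-m')_+^2\le CV(m')\le C\Var M.$$
This proves Theorem \ref{thm-mean}.\qed

\medskip
We now verify \eqref{eq-rect}. We may assume that $N$ is large. Let $s=g\log N$. Then $s_x\le s+C$ everywhere, by \eqref{eq-halfplane} below, and $s_x\ge s-C$ on a positive fraction of $D$, by \eqref{eq-disc}. Clearly $m_D\le C_Ks$. Writing $m_D=\mu(s)+\lambda$, where $\lambda\ge-C$, Lemma \ref{lem-psi} gives
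$$1\asymp Z(m_D)\asymp_KNL\,\psi(s,m_D)\asymp_K\frac LN(1+\lambda_+)e^{-\gamma\lambda-\lambda^2/2s}.$$
It follows that $1+\lambda_+\asymp_K\log(eL/N)$, and then that
$$\frac{m_D^2}{2s}=\log(NL)-\frac32\log s+\log\log\frac{eL}N+O_K(1).$$
Taking square roots and applying Theorem \ref{thm-mean} yields \eqref{eq-rect}.

\section{The left tail in a box}\label{sec-left}

In this section we prove Theorem \ref{thm-left}. Let $D=V_N$, $\kappa=0$, $m=\mu(t)$ and $R=e^{t/g}\in[1,N]$. Let $d(x)$ be the distance from $x$ to $\Z^2\setminus V_N$, and let $\bar y$ be the reflection of $y$ in the horizontal axis. Comparison with half-planes gives
\begin{equation}\label{eq-halfplane}
G_D(x,y)\le a(x-\bar y)-a(x-y),\qquad s_x\le g\log d(x)+C .
\end{equation}

\subsection{Upper bound on the probability}
As in \cite{Di}, we use small boxes near the boundary. Let $r=\lceil R\rceil$. Along the bottom side of $V_N$, place $k=\lfloor(N+1)/(r+1)\rfloor\ge cN/R$ squares $\Lambda_1,\dots,\Lambda_k$ of side $r$, separated by single columns. Let $\Lambda_i'$ consist of the points at distance at least $r/4$ from $\Lambda_i^c$. Write $\X=\X^U+\phi$ with $U=\bigcup_i\Lambda_i$.

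For $x\in\Lambda_i'$, we have $\Var\phi_x=s_x-G_{\Lambda_i}(x,x)\le C$ by \eqref{eq-disc} and \eqref{eq-halfplane}. If also $y\in\Lambda_j'$ with $j\ne i$, then $|x-y|\ge cr|i-j|$ and
$$\Cov(\phi_x,\phi_y)=G_D(x,y)\le\frac g2\log\Big(1+\frac{4r^2}{|x-y|^2}\Big)+\frac C{|x-y|^2}\le\frac C{|i-j|^2}.$$

Let $y_i$ maximize $\X^U$ over $\Lambda_i'$, and let $I=\{i:\X^U_{y_i}\ge m+1\}$. The events $\{i\in I\}$ are independent, and each has probability at least $c$. This follows from Lemmas \ref{lem-log} and \ref{lem-psi}(d) when $t$ is large, and is trivial when $t$ is bounded.

Given $\X^U$, the sum $\sum_{i\in I}\phi_{y_i}$ is a centered Gaussian variable of variance at most $C|I|$. On $\{\X_D^*\le m\}$ it is at most $-|I|$. Hence
$$P(\X_D^*\le m)\le Ee^{-c|I|}\le e^{-cN/R}.$$

\subsection{Lower bound on the probability}
By Lemma \ref{lem-cell}, Lemma \ref{lem-psi}(a),(d) and \eqref{eq-halfplane}, there is a constant $C_4$ with the following property. If $A\subset D$ lies in a square of side $\rho\ge1$ and $d\le\rho$ on $A$, then
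\begin{equation}\label{eq-block}
P\big(\max_A\X_x\le\mu(g\log\rho)+C_4\big)\ge1/2 .
\end{equation}
Let $K$ be a large absolute constant. Put $\rho_0=\max\{1/2,R/K\}$, $\rho_j=2^j\rho_0$ and
$$f(x)=K\log_+\big(2d(x)/\rho_0\big).$$
At most $4N$ points of $D$ have any given value of $d$, so
$$\EE(f)\le CN\sum_{j>\rho_0/2}j^{-2}\le CN/R.$$

Split $D$ into the layers $\{d\le\rho_0\}$ and $\{\rho_{j-1}<d\le\rho_j\}$, $j\ge1$. If the $j$th layer is nonempty, then $\rho_j\ge1$, and on that layer
$$m+f\ge\mu(g\log\rho_j)+C_4,$$
provided $K$ is large. Indeed, for $j=0$ we have $\rho_0=R/K$. For $j\ge1$ we have $\rho_j\le2^jR$ and $f\ge Kj\log2$.

The $j$th layer is covered by $CN/\rho_j$ squares of side $\rho_j$, for a total of at most $CN/R$ squares. By \eqref{eq-block} and Lemma \ref{lem-gauss}(c),
$$P(\X\le m+f\text{ on }D)\ge2^{-CN/R}.$$
The Cameron--Martin formula and the Cauchy--Schwarz inequality give
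$$P(\X\le m+f\text{ on }D)^2\le e^{\EE(f)}P(\X_D^*\le m).$$
Therefore $P(\X_D^*\le m)\ge e^{-CN/R}$.

Finally, if $\mu(t)=m_N-\lambda$ with $0\le\lambda\le m_N/2$, then $t\asymp\log N$, so $g\log N-t=\lambda/\alpha+O(1)$. Since $1/(\alpha g)=\sqrt{\pi/8}$, the second assertion of Theorem \ref{thm-left} follows.\qed

\section{Proof of Proposition \ref{prop-brw}}\label{sec-brw}

The arguments are variants of the barrier method of Bramson \cite{Br}; see also \cite{Ai,Ro}, and \cite{Lu,CL} for upper deviations of branching random walks. We give the details because we need bounds that are uniform for $m\le Ks$ and, in (b), uniform in $A$.

Write $m=\gamma s+\lambda$ and set
$$\theta=\pi-\gamma^2/2,\qquad\omega(t)=e^{\theta t}(1+t)^{-3/2}.$$
By \eqref{eq-theta}, $\theta s\le\frac32\log(1+s)$. By concavity of the logarithm, for $0\le t\le s$,
\begin{equation}\label{eq-omega}
\omega(t)\le1,\qquad\omega(t)\omega(s-t)\le C\big(1+t\wedge(s-t)\big)^{-3/2}.
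\end{equation}
Let $\BM$ be a standard Brownian motion and $W(t)=\BM_t-\gamma t$. For a nonnegative functional $\Gamma$ of the path up to time $t$, Girsanov's formula reads
\begin{equation}\label{eq-gir}
e^{\pi t}E\,\Gamma(W)=e^{\theta t}E\big[e^{-\gamma\BM_t}\Gamma(\BM)\big].
\end{equation}
Combined with \eqref{eq-A1}, it gives, for $\Delta\ge0$, $b\ge1$ and $t\in\{0\}\cup[v,\infty)$,
\begin{equation}\label{eq-ballot}
e^{\pi t}P\big(\max_{[0,t]}W\le\Delta,\ W(t)\ge\Delta-b\big)\le C\omega(t)(1+\Delta)b^2e^{\gamma(b-\Delta)}.
\end{equation}
(For $t=0$, the event is empty unless $\Delta\le b$.)

\subsection{Proof of (a)}
If $\lambda\le1$, then $H(s,m)\ge c$ and there is nothing to prove. Let $\lambda>1$ and $W_x(t)=\brw_x(t)-\gamma t$. Generation $j$ of the tree has $4^j=e^{\pi jv}$ vertices.

For integers $u\ge0$ and $1\le j\le n$, put $y=\lambda+u$ and $t=jv$. Let $E_{u,j}$ be the event that, for some $x$, the path $W_x$ first hits $y$ during $(t-v,t]$, stays below $y+1$ on $[0,s]$, and ends in $[\lambda,\infty)$. These events cover $\{\max\brw_x\ge m\}$.

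Call a vertex $z$ of generation $j$ marked if its path first hits $y$ during $(t-v,t]$ and stays below $y+1$ up to time $t$. Put $\Delta_z=y+1-W_z(t)$. Let $\tau_y$ be the hitting time of $y$ by $\BM$. By \eqref{eq-gir}, the strong Markov property at $\tau_y$, and \eqref{eq-A2},
\begin{align*}
E\sum_{z\text{ marked}}(1+\Delta_z)&\le Ce^{\theta t}e^{-\gamma y}P(t-v<\tau_y\le t)\\
&\le C\omega(t)\,\lambda(1+u)\,e^{-\gamma(\lambda+u)-\lambda^2/2s}.
\end{align*}
Condition on the first $j$ generations. By a union bound and \eqref{eq-ballot} with $b=u+1$, a marked $z$ has a descendant $x$ as in $E_{u,j}$ with probability at most
$$\min\big\{1,\,C\omega(s-t)(1+\Delta_z)(1+u)^2e^{\gamma u}\big\}\le C\omega(s-t)^{3/4}(1+\Delta_z)(1+u)^2e^{3\gamma u/4}.$$
Here we used $\min\{1,q\}\le q^{3/4}$. Together with \eqref{eq-omega}, this yields
$$P(E_{u,j})\le C\lambda e^{-\gamma\lambda-\lambda^2/2s}\,(1+u)^3e^{-\gamma u/4}\big(1+t\wedge(s-t)\big)^{-9/8}.$$
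Summing over $u$ and $j$ and using Lemma \ref{lem-psi}(d) proves (a).

\subsection{Proof of (b)}
Now let $W_x(t)=\mbrw_x(t)-\gamma t$. Let $j_0$ be a large absolute constant. For integers $0\le j\le s$, set $L_j=(j\wedge(s-j))^{1/10}$ if $j\wedge(s-j)\ge j_0$, and $L_j=0$ otherwise. Define
\begin{align*}
\CC_x=\big\{&\max_{[0,s]}W_x\le\lambda+2,\quad W_x(s)\in[\lambda,\lambda+1],\\
&W_x(s-j)\le\lambda+2-L_j\text{ for all integers }0\le j\le s\big\},
\end{align*}
and $h=\sum_{x\in A}\one_{\CC_x}$. If $h\ge1$, then $\max_A\mbrw_x\ge m$.

Given $\BM_s\in[\lambda,\lambda+1]$, the process $\lambda+2-\BM$ is a Brownian bridge from $\lambda+2$ to a point of $[1,2]$. By \eqref{eq-A0}, it stays positive with probability at least $c\chi(s,m)$. Conditionally on this, by \eqref{eq-A3}, it violates one of the constraints at the times $s-j$ with probability at most $C\sum_{k\ge j_0}k^{-6/5}$. We fix $j_0$ so that this is at most $1/2$. Then \eqref{eq-gir} and \eqref{eq-Phi} give
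$$P(\CC_x)\ge c_K\,e^{-\gamma^2s/2-\gamma\lambda}\,s^{-1/2}e^{-\lambda^2/2s}\chi(s,m)\ge c_K\psi(s,m).$$

For distinct $x,y\in A$, let $j=\lfloor g\log|x-y|_\infty\rfloor\in[0,s]$. The increments of $W_y$ after time $s-j$ are independent of the whole path $W_x$ and of $W_y(s-j)$, jointly. On $\CC_y$, the gap $\Delta=\lambda+2-W_y(s-j)$ is at least $L_j$. By \eqref{eq-ballot} with $b=2$ and \eqref{eq-omega},
$$P(\CC_x\cap\CC_y)\le CP(\CC_x)e^{-\pi j}\sup_{\Delta\ge L_j}(1+\Delta)e^{-\gamma\Delta}\le CP(\CC_x)e^{-\pi j-L_j}.$$
For fixed $x$, at most $Ce^{\pi j}$ points $y$ give the value $j$, and $\sum_je^{-L_j}\le C$. Hence $Eh^2\le CEh$, and
$$P(h\ge1)\ge\frac{(Eh)^2}{Eh^2}\ge c_K|A|\psi(s,m).$$
This proves (b).\qed

\appendix
\section{Brownian estimates}

The facts on Brownian motion and Bessel processes used here can be found in \cite{RY}. By the reflection principle, a Brownian bridge of duration $t$ from $b>0$ to $b'>0$ satisfies
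\begin{equation}\label{eq-A0}
P(\text{the bridge stays positive})=1-e^{-2bb'/t}.
\end{equation}
Integrating over the endpoint and using $1-e^{-q}\le q$, we get
\begin{equation}\label{eq-A1}
P\big(\max_{[0,t]}\BM\le\Delta,\ \BM_t\ge\Delta-b\big)\le\Delta b^2t^{-3/2}.
\end{equation}

For $y\ge1$ and $t\in\{v,2v,\dots\}$,
\begin{equation}\label{eq-A2}
P(t-v<\tau_y\le t)\le Cy(1+t)^{-3/2}e^{-y^2/2t}.
\end{equation}
For $t\ge2v$ this follows from the density $y(2\pi r^3)^{-1/2}e^{-y^2/2r}$ of $\tau_y$. For $t=v$, the left side equals $2\bar\Phi(y/\sqrt v)$.

Finally, let $\mathfrak z$ be a Brownian bridge of duration $s$ from $b>0$ to $b'>0$, conditioned to stay positive. Then, uniformly in $b$ and $b'$,
\begin{equation}\label{eq-A3}
P(\mathfrak z(t)\le L)\le CL^3\big(t\wedge(s-t)\big)^{-3/2}.
\end{equation}
Indeed, $\mathfrak z$ is a three-dimensional Bessel bridge. That is, it is the norm of a Brownian motion in $\mathbb R^3$, conditioned on its norm at time $s$. If we condition further on its position at time $s$, then its position at time $t$ is Gaussian with covariance $t(s-t)/s$ times the identity. The density of this vector is at most $C(t\wedge(s-t))^{-3/2}$, which gives \eqref{eq-A3}.

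\end{document}
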